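\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Spin}{\mathbf{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\hgt}{\mathfrak{h}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\N}{\mathrm{N}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\title{Large eigenfunctions on arithmetic hyperbolic manifolds}
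\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed arithmetic hyperbolic manifold of dimension $n\geq 4$, $n\neq 7$, carries Laplace eigenfunctions whose sup norms grow like a power of the eigenvalue. Such growth was previously known only for manifolds defined by quadratic forms. The exponent that we obtain is explicit, and it lies within $2$ of the exponent in the general upper bound.

We also prove power growth for all quaternionic $7$-manifolds, and for the trialitarian ones whose algebraic group contains a subgroup of type $G_2$. The main tool is an estimate for the number of rational isometries $\gamma$ of bounded height with $\gamma-1$ of given rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M=\Gamma\backslash\HH^n$ be a closed hyperbolic manifold and $\Delta\geq0$ its Laplace operator. By an \emph{eigenfunction of frequency $\lambda$} we mean a function $\varphi$ on $M$ with $\Delta\varphi=\lambda^2\varphi$ and $\|\varphi\|_2=1$. As on any closed Riemannian $n$-manifold, one has $\|\varphi\|_\infty\ll(1+\lambda)^{(n-1)/2}$.

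\begin{definition}
The \emph{growth exponent} $e(M)$ is the supremum of those $\delta$ for which $M$ has eigenfunctions of arbitrarily large frequency satisfying $\|\varphi\|_\infty\geq\lambda^\delta$. We say that $M$ has \emph{power growth} if $e(M)>0$.
\end{definition}

Thus $0\leq e(M)\leq (n-1)/2$. Iwaniec and Sarnak \cite{IS} conjectured that hyperbolic surfaces never have power growth, while Rudnick and Sarnak \cite{RS} found arithmetic $3$-manifolds that do. This raised the problem of deciding which arithmetic manifolds have power growth; see \cite{Sa} and \cite[\S1]{BM20}.

In the terminology of \cite{BBKS}, an arithmetic hyperbolic manifold is of \emph{type I} if it is defined by a quadratic form, and of \emph{type II} if it is defined by a skew-Hermitian form over a quaternion division algebra. Type II occurs in every odd dimension. The only other arithmetic manifolds of dimension $n\geq4$ are the \emph{trialitarian} ones, which have dimension $7$. Our main result treats types I and II together.

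\begin{theorem}\label{thm:main}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of type I or II. Put $d=1$ for type I and $d=2$ for type II, and assume that $n>2d$. Then
\[
e(M)\geq\max\Big\{\frac{n-2d}{3},\ \frac{n-2d-1}{2}\Big\}.
\]
In particular, a manifold of type II has $e(M)\geq1/3$ if $n=5$, and $e(M)\geq(n-5)/2$ if $n\geq7$.
\end{theorem}

No congruence condition is imposed on $\Gamma$, and there is no need to pass to a finite cover. The theorem settles the problem in all but one of the dimensions above three.

\begin{corollary}\label{cor:main}
Every closed arithmetic hyperbolic manifold $M$ of dimension $n\geq4$, $n\neq7$, has power growth, and
\[
\max\Big\{\frac13,\frac{n-5}{2}\Big\}\leq e(M)\leq\frac{n-1}{2}.
\]
\end{corollary}

In dimension $7$ we also reach infinitely many trialitarian commensurability classes.

\begin{theorem}\label{thm:triality}
Let $M$ be a trialitarian hyperbolic $7$-manifold whose algebraic $k$-group contains a $k$-subgroup of type $G_2$. Then $e(M)\geq1/10$.
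\end{theorem}

Let us compare these statements with earlier work. The examples of \cite{RS} are theta lifts and have exponent $1/2$. Mili\'cevi\'c \cite{Mi} obtained the same exponent for $3$-manifolds of type I by amplification. Donnelly \cite{Do} extended the theta method to manifolds of type I and dimension $n\geq5$, with exponent $(n-4)/2$. Brumley and Marshall improved this to $(n-2)/2$ for odd $n$ \cite{BM23}. In \cite{BM20} they proved power growth, with an ineffective exponent, for a large class of locally symmetric spaces. Their theorem requires a Cartan involution defined over the ground field. They state the expectation that their hypotheses can be relaxed.

For hyperbolic manifolds of dimension $n\geq 4$, a rational Cartan involution exists only in type I (Section~\ref{sec:noCartan}). None of the results above applies to type II or to the trialitarian family, and to our knowledge power growth was not known for any manifold of these types. For type I and even $n\geq6$, Theorem~\ref{thm:main} raises Donnelly's exponent to $(n-3)/2$. For $n=4$ it gives the effective exponent $2/3$. For type I and odd $n$ it is weaker than the exponents of \cite{Mi,BM23}.

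We make no claim about trialitarian groups without a subgroup of type $G_2$, or about $3$-manifolds that are not of type I. Nor do we claim that the exponents are optimal; see Remark~\ref{rem:loss}.

The proof follows the strategy of \cite{Mi,BM20}: one compares the returns of a special point under Hecke correspondences with the trace of those correspondences. There are two new ingredients. First, we use a compact rational subgroup that need not be maximal compact or symmetric. In type II it is the subgroup fixing a closed geodesic pointwise. Second, we do not estimate orbital integrals. We use a non-negative kernel supported near the diagonal, which turns the trace into a counting problem in the spirit of Sarnak and Xue \cite{SX}. We solve that problem by sorting isometries $\gamma$ according to the rank of $\gamma-1$ (Theorem~\ref{thm:count}). This allows Hecke operators at primes as large as the frequency, and it accounts for the size of the exponent.

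\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes the groups, heights and Hecke operators. The counting theorem is proved in Section~\ref{sec:count} and the amplification inequality in Section~\ref{sec:amp}. In Section~\ref{sec:proofs} we deduce Theorems~\ref{thm:main} and~\ref{thm:triality}. Section~\ref{sec:examples} contains examples.

\subsection*{Notation}
\begin{itemize}
\item $k$ is a totally real number field with a distinguished real place $v_0$. Its ad\`eles and finite ad\`eles are $\A$ and $\A_f$. Absolute values are normalised so that the product formula holds, and $\N\p$ is the norm of a prime $\p$.
\item Bold letters denote algebraic $k$-groups.
\item The constants in $\ll$ and $\asymp$ may depend on $M$, on the choices made in Section~\ref{sec:prelim}, and on exponents such as $\delta$, $s$ and $\varepsilon$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

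\subsection{Arithmetic lattices}
We refer to \cite[\S\S2--3]{BBKS} for the following description. Each manifold $M$ considered here comes from a connected anisotropic $k$-group $\G$ that is compact at all real places other than $v_0$.

In types I and II, let $D$ be $k$ if $d=1$, and a quaternion division algebra over $k$ split at all real places if $d=2$. Let $V=D^m$ with $dm=n+1$. It carries a non-degenerate form $h$, which is symmetric if $d=1$ and skew-Hermitian if $d=2$. The group $\G$ is the identity component of the isometry group of $h$, and $\G(k_{v_0})\cong\SO(n,1)$. Over a field that splits $D$, Morita equivalence replaces $V$ by a quadratic space $W$ of dimension $n+1$. We measure ranks and determinants on $W$, so a subspace of dimension $r$ over $D$ has \emph{rank} $dr$. For $\gamma\in\G(k)$ the rank of $\gamma-1$ is even, because $\det\gamma=(-1)^{\rk(\gamma-1)}$.

In the trialitarian case $\G$ is simply connected of type ${}^6D_4$, and $\G(k_{v_0})\cong\mathrm{Spin}(7,1)$.

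In all cases put $G^+=\G(k)\cap\G(k_{v_0})^\circ$. This group acts on $\HH^n$ with finite central kernel. The lattice $\Gamma$ acts on $\G$ by $k$-automorphisms and is commensurable with the images of the arithmetic subgroups of $G^+$.

Choose a compact open subgroup $K=\prod_v K_v$ of $\G(\A_f)$ with one torsion-free factor. In types I and II we also require it to preserve the norms fixed in Section~\ref{sec:heights}. It has finitely many images under $\Gamma$, and after intersecting them we may assume that $K$ is $\Gamma$-invariant. Then $\Lambda=G^+\cap K$ acts freely on $\HH^n$ and is normalised by $\Gamma$. Any $\Gamma\Lambda$-invariant eigenfunction is an eigenfunction on $M$. Hence we replace $\Gamma$ by $\Gamma\Lambda$, which may have torsion, and assume that $\Lambda\lhd\Gamma$. We fix a bounded fundamental domain $F$ for $\Lambda$.

\subsection{Heights}\label{sec:heights}
This subsection concerns types I and II. Fix a maximal order $\mathcal O$ of $D$. At a finite place $v$ give $V_v$ the norm with unit ball $\mathcal O_v^m$. At a real place use the standard Euclidean norm on $W_v\cong\R^{n+1}$. Subspaces $U$ and their duals $U^*$ receive the induced norms. We make $U^*$ a right $D$-space through the standard involution of $D$, so that sesquilinear forms on $U$ are $D$-linear maps $U\to U^*$.

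A linear map $f$ between such normed spaces is diagonal in suitable orthonormal bases, and so has singular values $s_1\geq s_2\geq\cdots$ at $v$. Where $D$ splits these are taken on $W_v$. Where it ramifies, a diagonal entry $x$ contributes $|\mathrm{Nrd}\,x|_v^{1/2}$ twice. Put
\[
|\det f|_v=\prod_i s_i,\qquad \hgt_v(f)=\prod_i\max\{1,s_i\},\qquad \hgt(f)=\prod_v\hgt_v(f).
\]
The following properties come from the usual inequalities for singular values.
\begin{itemize}
\item[(H1)] If $f$ is invertible, then $\hgt_v(f)=|\det f|_v\,\hgt_v(f^{-1})$.
\item[(H2)] The non-zero singular values of $f$ do not change if we follow $f$ by an isometric embedding or precede it by the restriction map $V^*\to U^*$.
\item[(H3)] If $g$ has norm at most $C$ at $v$, then $\hgt_v(f+g)$ and $\hgt_v(fg)$ are $\ll_C\hgt_v(f)$. The constant is $1$ if $v$ is finite and $C=1$.
\end{itemize}

The \emph{height} of a subspace $U\subset V$ is $H(U)=\prod_v|\det j|_v$, where $j\colon D^r\to U$ is any isomorphism over $k$. By the product formula this does not depend on $j$, and every isomorphism $B\colon U\to U^*$ over $k$ satisfies
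\begin{equation}\label{eq:product}
\prod_v|\det B|_v=H(U)^{-2}.
\end{equation}

For a sesquilinear form $B$ put $B^\dagger(u,u')=(-1)^{d-1}\overline{B(u',u)}$, so that $h^\dagger=h$. Let $\cS(U)$ be the $k$-vector space of forms $S$ on $U$ with $S^\dagger=-S$. If $U$ has rank $\rho$, then over a splitting field $\cS(U)$ becomes the space of alternating forms in $\rho$ variables.

We use Godement's criterion for the convergence of Eisenstein series (\cite[II.1.5]{MW}, see also \cite[\S2]{FMT}) in the following form. Let $X$ be the quotient of a semisimple $k$-group by a parabolic $k$-subgroup, and let $H_{\mathrm{ac}}$ be an anticanonical height on $X$. Then $\sum_{x\in X(k)}H_{\mathrm{ac}}(x)^{-s}$ converges for $s>1$.

On the variety of subspaces of $V$ of rank $\rho$ we have $H_{\mathrm{ac}}\asymp H^{n+1}$. Therefore
\begin{equation}\label{eq:G1}
\sum_{\rk U=\rho}H(U)^{-s}<\infty\qquad(s>n+1).
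\end{equation}
For $\rho=dr\geq2$, the graph of $S\in\cS(D^r)$ is a maximal isotropic subspace of the hyperbolic space $D^r\oplus(D^r)^*$, of height $\asymp\hgt(S)$. On the variety of these subspaces $H_{\mathrm{ac}}\asymp H^{\rho-1}$. Therefore
\begin{equation}\label{eq:G2}
\sum_{S\in\cS(D^r)}\hgt(S)^{-s}<\infty\qquad(s>\rho-1).
\end{equation}

\subsection{Hecke operators}\label{sec:hecke}
We now choose a connected $k$-subgroup $\bH<\G$ with $\bH(k_{v_0})$ compact, and a cocharacter $\mu$ of $\bH$.

In types I and II, the density of $V$ in $V_{v_0}$ gives a $D$-line of signature $(d-1,1)$ at $v_0$. Its orthogonal complement is definite of rank $n+1-d\geq3$. Let $\bH$ be the special orthogonal group of this complement, and let $\mu(t)=\mathrm{diag}(t,1,\dots,1,t^{-1})$.

In the setting of Theorem~\ref{thm:triality}, let $\bH$ be the subgroup of type $G_2$. It is compact at $v_0$, since the split real form of $G_2$ has rank $2$. Let $\mu$ be the coroot of a long root of $\bH$. The $8$-dimensional representations of $\G$ restrict to $\bH$ as $7\oplus1$, so $\mu$ is the coroot $(1,1,0,0)$ of $D_4$.

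For almost every prime $\p$ at which $\G$, $\bH$ and $D$ split, the groups $K_\p$ and $K_\p\cap\bH(k_\p)$ are hyperspecial and correspond to points in the apartments of split maximal tori containing the image of $\mu$; see \cite[\S2.2]{BM20}. For such a prime, with uniformiser $\varpi$, put
\[
C_\p=K\mu(\varpi)K\subset\G(\A_f).
\]
This set is invariant under inversion. It is also $\Gamma$-invariant, because $\Gamma$ preserves $K$ and the conjugacy class of $\mu$.

Let $\deg_\G\p$ be the number of cosets of $K$ in $C_\p$, and let $\deg_\bH\p$ be the analogous number for $\bH$. In a split group this number is $\asymp\N\p^{\,c}$, where $c$ is the value of the sum of the positive roots on the dominant conjugate of $\mu$ \cite[Proposition 7.4]{Gr}. Hence
\begin{equation}\label{eq:degrees}
(\deg_\G\p,\ \deg_\bH\p)\asymp
\begin{cases}
(\N\p^{\,n-1},\ \N\p^{\,n-1-d})&\text{in types I and II},\\
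(\N\p^{10},\ \N\p^{6})&\text{in the trialitarian case}.
\end{cases}
\end{equation}
We call such a prime \emph{good} if $C_\p\subset G^+K$. In types I and II we also discard finitely many primes, so that a good $\p$ is odd and $K_\p$ is the stabiliser of a unimodular lattice $L_\p\subset W_\p$ that defines the norm.

\begin{lemma}\label{lem:good}
For large $P$, the set $\mathcal P(P)$ of good primes with $P\leq\N\p\leq2P$ has $\asymp P/\log P$ elements.
\end{lemma}

\begin{proof}
If $\G$ is simply connected, then $G^+K=\G(\A_f)$ by strong approximation \cite[Theorem 7.12]{PR}, and Chebotarev's theorem applies.

In types I and II let $\theta$ be the spinor norm. Strong approximation for the spin cover $\Spin$ shows that $G^+K$ contains every $g\in\G(\A_f)$ with $\theta(g)\in\theta(G^+)\theta(K)$. By the Hasse principle for $H^1(k,\Spin)$ \cite[Theorem 6.6]{PR}, every totally positive element of $k$ lies in $\theta(G^+)$. Outside a finite set $\Sigma$ of finite places, $\theta(K_v)$ is the group of unit square classes. Since $\theta(\mu(\varpi))=\varpi$, we get $C_\p\subset G^+K$ whenever $\p$ has a totally positive generator that is a square at all places of $\Sigma$. This condition and the splitting conditions hold for almost all primes that split completely in a suitable finite extension of $k$. We again apply Chebotarev's theorem.
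\end{proof}

A $\Lambda$-invariant function $f$ on $\HH^n$ defines a function $\tilde f$ on $\HH^n\times\G(\A_f)/K$, invariant under $G^+$, by
\[
\tilde f(x,\gamma K)=f(\gamma^{-1}x)\quad(\gamma\in G^+),\qquad \tilde f(x,gK)=0\quad(g\notin G^+K).
\]
For a good prime, right convolution by $C_\p$ preserves functions of this form. It induces the Hecke operator
\[
T_\p f(x)=\sum_{\gamma\in\Lambda\backslash(G^+\cap C_\p)}f(\gamma x).
\]
These operators are self-adjoint. They commute with each other, with $\Gamma$, and with all convolution operators given by radial kernels on $\HH^n$. We fix an orthonormal basis $\mathcal B$ of $L^2(\Gamma\backslash\HH^n)$ consisting of real joint eigenfunctions of $\Delta$ and the $T_\p$. The large eigenfunctions will be found in $\mathcal B$.

\section{Counting rational isometries}\label{sec:count}

In this section $\G$ is of type I or II. For $\gamma\in\G(k)$, let $\pi(\gamma)$ be the product of the non-zero singular values of $\gamma-1$ at $v_0$.

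\begin{theorem}\label{thm:count}
Let $2\leq\rho\leq n$. For all $X\geq1$ and $\varepsilon>0$,
\[
\sum_{\substack{\gamma\in\G(k),\ \hgt(\gamma)\leq X\\ \rk(\gamma-1)=\rho}}\frac1{\pi(\gamma)}\ll X^{(n+\rho)/2+\varepsilon}.
\]
\end{theorem}

We encode $\gamma$ by the image of $1-\gamma$ together with a form on that image, and then sum over each in turn.

\subsection{The Wall form}
The next parametrisation is due to Wall \cite{Wa}. What we need in addition is its effect on heights.

\begin{lemma}\label{lem:wall}
There is an injective map $\gamma\mapsto(U,S)$ on $\G(k)\setminus\{1\}$, with $U=(1-\gamma)V$ and $S\in\cS(U)$, such that
\[
\hgt(\gamma)\asymp H(U)^2\,\hgt(S)\qquad\text{and}\qquad\pi(\gamma)^{-1}\ll\hgt(S).
\]
\end{lemma}

\begin{proof}
The identity $h(x,(1-\gamma)y)=h((1-\gamma^{-1})x,y)$ shows that $U^\perp=\ker(1-\gamma)$. Hence the formula
\[
B\big((1-\gamma)x,u'\big)=h(x,u')\qquad(x\in V,\ u'\in U)
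\]
defines a non-degenerate sesquilinear form $B$ on $U$. By construction $1-\gamma$ is the composite
\begin{equation}\label{eq:composite}
V\xrightarrow{\ h\ }V^*\longrightarrow U^*\xrightarrow{\ B^{-1}\ }U\hookrightarrow V,
\end{equation}
so $(U,B)$ determines $\gamma$. For $u=(1-\gamma)x$ and $u'=(1-\gamma)x'$ we have
\[
h(u,u')=2h(x,x')-h(x,\gamma x')-h(\gamma x,x')=h(x,u')+h(u,x').
\]
Thus $B+B^\dagger=h|_U$, and $S=B-\frac12h|_U$ lies in $\cS(U)$. The pair $(U,S)$ still determines $\gamma$.

The maps $h$, $h^{-1}$ and $\frac12h|_U$ have norm at most $C_v$ at $v$, where $C_v$ is independent of $U$ and equals $1$ for almost all $v$. Therefore (H1)--(H3), \eqref{eq:composite} and \eqref{eq:product} give
\[
\hgt(\gamma)\asymp\hgt(1-\gamma)\asymp\hgt(B^{-1})=H(U)^2\,\hgt(B)\asymp H(U)^2\,\hgt(S).
\]
By \eqref{eq:composite} we also have $\pi(\gamma)^{-1}\asymp|\det B|_{v_0}\leq\hgt(B)\asymp\hgt(S)$.
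\end{proof}

\subsection{Forms on a subspace}

\begin{lemma}\label{lem:forms}
Let $s>\rho-1$ with $\rho\geq2$. Uniformly in the subspace $U\subset V$ of rank $\rho$,
\[
\sum_{S\in\cS(U)}\hgt(S)^{-s}\ll H(U)^{\rho-1}.
\]
\end{lemma}

\begin{proof}
Choose a compact set $\Omega\subset\cS(V)\otimes\A$ with $\cS(V)+\Omega=\cS(V)\otimes\A$. The restriction map $\cS(V)\to\cS(U)$ is surjective and does not increase norms. Hence $\Omega|_U$ contains a fundamental domain for $\cS(U)$ in $\cS(U)\otimes\A$. By (H3) we have $\hgt(S+\omega|_U)\asymp\hgt(S)$ for $\omega\in\Omega$, uniformly in $U$. It follows that
\[
\sum_{S\in\cS(U)}\hgt(S)^{-s}\asymp I(U):=\int_{\cS(U)\otimes\A}\hgt(S)^{-s}\,dS,
\]
where the Haar measure gives $\cS(U)$ covolume $1$. In particular $I(D^r)$ is finite by \eqref{eq:G2}, where $dr=\rho$.

Take an isomorphism $j\colon D^r\to U$ over $k$. Take also isometries $\kappa_v\colon D_v^r\to U_v$, equal to $j$ for almost all $v$. Write $j=\kappa a$ with $a\in\mathrm{GL}_r(D\otimes\A)$, so that $|\det a|_\A=H(U)$. Pull-back by $j$ preserves the Haar measures, and pull-back by $\kappa$ preserves $\hgt$. The action of $a$ on $\cS(D^r)\otimes\A$ has modulus $|\det a|_\A^{\rho-1}$, since over a splitting field it is an exterior square. Thus $I(U)=H(U)^{\rho-1}I(D^r)$.
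\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}
Put $s=(n+\rho)/2+\varepsilon$. If $\hgt(\gamma)\leq X$, then $X/(H(U)^2\hgt(S))\gg1$ by Lemma~\ref{lem:wall}. The sum in the theorem is therefore
\[
\ll\sum_{\rk U=\rho}\ \sum_{S\in\cS(U)}\hgt(S)\Big(\frac{X}{H(U)^2\,\hgt(S)}\Big)^{s}
=X^s\sum_{\rk U=\rho}H(U)^{-2s}\sum_{S\in\cS(U)}\hgt(S)^{-(s-1)}.
\]
As $\rho\leq n$, we have $s-1>\rho-1$. Lemma~\ref{lem:forms} then bounds this expression by a constant times
\[
X^s\sum_{\rk U=\rho}H(U)^{\rho-1-2s}=X^s\sum_{\rk U=\rho}H(U)^{-(n+1+2\varepsilon)}.
\]
The last series converges by \eqref{eq:G1}. \qed

\section{Amplification at a point with compact stabiliser}\label{sec:amp}

Here $\G$ is any of the groups of Section~\ref{sec:hecke}. For large $P$ put
\[
A=\sum_{\p\in\mathcal P(P)}T_\p,\qquad\alpha=\sum_{\p\in\mathcal P(P)}\deg_\bH\p.
\]
Then $A^2f(x)=\sum_{\gamma\in\Lambda\backslash G^+}w(\gamma)f(\gamma x)$, where
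\[
w=\sum_{\p,\q\in\mathcal P(P)}1_{C_\p}*1_{C_\q}
\]
and the convolution is normalised by $\vol K=1$. For large $T$ put
\[
\nu(\gamma)=\vol\{x\in F:\dist(x,\gamma x)\leq2/T\},\qquad
\beta=\sum_{\gamma\in G^+}w(\gamma)\,\nu(\gamma).
\]
The elements with $\nu(\gamma)\neq0$ lie in a fixed compact subset of $\G(k_{v_0})$. Since $\Lambda$ acts freely and cocompactly, $\nu$ vanishes on $\Lambda\setminus\{1\}$ for large $T$.

\subsection{Hecke returns}
The compact connected group $\bH(k_{v_0})$ fixes a point $x_0\in\HH^n$, and $\bH(k)\subset G^+$. For a continuous $\Lambda$-invariant function $f$ define
\[
z(f)=\int_{\bH(k)\backslash\bH(\A_f)}\tilde f(x_0,\eta)\,d\eta.
\]
The domain of integration is compact. So $z$ is a finite, non-empty, positive combination of point evaluations.

\begin{lemma}\label{lem:returns}
If $f\geq0$, then $z(Af)\geq\alpha\,z(f)$.
\end{lemma}

\begin{proof}
Among the cosets of $K$ in $C_\p$ there are at least $\deg_\bH\p$ of the form $\eta'K$ with $\eta'\in\bH(k_\p)$. By the invariance of $d\eta$, each of them contributes exactly $z(f)$ to $z(T_\p f)$. The other cosets contribute non-negative amounts.
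\end{proof}

\subsection{The amplification inequality}

\begin{prop}\label{prop:amp}
Let $\delta\geq0$, and suppose that $\|\varphi\|_\infty\ll(1+\lambda_\varphi)^\delta$ for all $\varphi\in\mathcal B$. Then $\alpha\ll T^\delta\beta^{1/2}$ for all large $P$ and $T$.
\end{prop}

\begin{proof}
Fix a smooth function $b\geq0$ on $[0,\infty)$ that equals $1$ near $0$ and is supported in $[0,1]$. Let $E$ be the operator with radial kernel $T^nb(T\dist(x,y))$. Each $\varphi\in\mathcal B$ is an eigenvector of $E$ and of $A$, with real eigenvalues $e_\varphi$ and $a_\varphi$.

Let $u$ be the $\Gamma$-invariant function such that $\langle f,u\rangle=z(Ef)$ for all $\Gamma$-invariant $f$. It is a fixed positive combination of periodisations of the kernel. Hence $u\geq0$, $\|u\|_2^2\asymp T^n$, and $\|\Delta^ju\|_2\ll T^{2j}\|u\|_2$ for every integer $j\geq0$. H\"older's inequality then gives
\begin{equation}\label{eq:sobolev}
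\sum_{\varphi}(1+\lambda_\varphi)^{2\delta}\langle\varphi,u\rangle^2\ll T^{2\delta}\|u\|_2^2 .
\end{equation}

The kernel of $E^2$ is $O(T^n)$ and vanishes at distances greater than $2/T$. Computing the trace of the positive operator $A^2E^2$ on $L^2(\Lambda\backslash\HH^n)$ from its kernel, we find
\begin{equation}\label{eq:trace}
\sum_{\varphi}a_\varphi^2e_\varphi^2\leq\mathrm{tr}(A^2E^2)\ll T^n\beta .
\end{equation}

Since $Eu\geq0$, Lemma~\ref{lem:returns} gives
\[
\langle Au,u\rangle=z(AEu)\geq\alpha\,z(Eu)=\alpha\|u\|_2^2 .
\]
On the other hand, $\langle\varphi,u\rangle=e_\varphi z(\varphi)$, and $|z(\varphi)|\ll(1+\lambda_\varphi)^\delta$ by assumption. Using the Cauchy--Schwarz inequality, \eqref{eq:sobolev} and \eqref{eq:trace}, we obtain
\[
\langle Au,u\rangle=\sum_\varphi a_\varphi\langle\varphi,u\rangle^2
\ll\sum_\varphi|a_\varphi e_\varphi|\,(1+\lambda_\varphi)^\delta|\langle\varphi,u\rangle|
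\ll T^{n/2+\delta}\beta^{1/2}\|u\|_2 .
\]
Compare the two estimates and use $\|u\|_2\asymp T^{n/2}$.
\end{proof}

\subsection{Points that are moved a short distance}

\begin{lemma}\label{lem:volume}
Let $\gamma\in G^+$ have image $\bar\gamma\in\SO(n,1)^\circ$, and let $s_1\geq s_2\geq\cdots$ be the singular values of $\bar\gamma-1$. If $s_j>0$, then
\[
\nu(\gamma)\ll\frac{1}{T^j\,s_1\cdots s_j}.
\]
\end{lemma}

\begin{proof}
Use the hyperboloid model in $\R^{n+1}$. If $x\in F$ and $\dist(x,\gamma x)\leq2/T$, then $|(\bar\gamma-1)x|\ll1/T$. The points $tx$ with $1\leq t\leq2$ obtained from such $x$ form a set of Lebesgue measure $\asymp\nu(\gamma)$. This set lies in a fixed ball. In suitable orthonormal coordinates it also lies in the slabs $|y_i|\ll1/(Ts_i)$ for $i=1,\dots,j$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

If $\delta>e(M)$, then the hypothesis of Proposition~\ref{prop:amp} holds, since only finitely many elements of $\mathcal B$ have frequency below a given bound. So in both proofs we fix $\delta>e(M)$ and bound it from below by estimating $\alpha$ and $\beta$.

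\subsection{Proof of Theorem~\ref{thm:main}}
We begin with the weights $w(\gamma)$.

\begin{lemma}\label{lem:weights}
We have $w(1)\ll P^n$, and $w(\gamma)\ll P$ for $\gamma\in G^+\setminus\Lambda$. If $w(\gamma)\nu(\gamma)\neq0$, then $\hgt(\gamma)\ll P^2$.
\end{lemma}

\begin{proof}
We have $w(1)=\sum_\p\deg_\G\p\ll P^n$ by \eqref{eq:degrees}. An element of $C_\p C_\q$ satisfies $\prod_{v<\infty}\hgt_v\leq\N\p\,\N\q$. The archimedean factors of $\hgt(\gamma)$ are bounded when $\nu(\gamma)\neq0$. This proves the first and last assertions.

Let $\gamma\notin\Lambda$ and $w(\gamma)\neq0$. If $\gamma\in C_\p C_\q$ with $\p\neq\q$, then $w(\gamma)=2$. Otherwise $\gamma\in C_\p C_\p$ for a unique $\p$. Put $L=L_\p$, and call two unimodular lattices \emph{neighbours} if their intersection has index $\N\p$ in each. Then $w(\gamma)$ is the number of common neighbours $L_1$ of $L$ and $\gamma L$.

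The spinor norm of $\gamma$ has even valuation at $\p$, so $\gamma L$ is not a neighbour of $L$. As $\gamma L\neq L$, the lattice $L\cap\gamma L$ has index at least $\N\p^2$ in $L$. The lattice $L\cap L_1\cap\gamma L$ has index at most $\N\p^2$, so it equals $L\cap\gamma L$. Thus $L\cap L_1$ is one of at most $\N\p+1$ lattices strictly between $L\cap\gamma L$ and $L$. It determines the neighbour $L_1$, and so $w(\gamma)\leq\N\p+1$.
\end{proof}

Next we claim that there is $c>0$ such that, for $P\leq cT$, no $\gamma$ with $\rk(\gamma-1)=n+1$ contributes to $\beta$. Suppose that such a $\gamma$ contributes. Then $n$ is odd, and the product formula gives
\[
|\det(\gamma-1)|_{v_0}\geq\hgt(\gamma-1)^{-1}\gg P^{-2}.
\]
On the other hand, $\gamma$ moves some $x\in F$ by at most $2/T$. So it lies within $O(1/T)$ of an element $\gamma_0\in\SO(n,1)^\circ$ that fixes $x$. As $n$ is odd, $\gamma_0$ also fixes a non-zero tangent vector at $x$. Hence $\gamma-1$ has two singular values of size $O(1/T)$, and $|\det(\gamma-1)|_{v_0}\ll T^{-2}$. The two bounds are incompatible for small $c$, which proves the claim.

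Now let $P\leq cT$, with $c\leq 1$. Every $\gamma\neq1$ that contributes to $\beta$ lies outside $\Lambda$, and $\rho=\rk(\gamma-1)$ satisfies $2\leq\rho\leq n$. Lemma~\ref{lem:volume} with $j=\rho$ gives $\nu(\gamma)\ll T^{-\rho}\pi(\gamma)^{-1}$. By Lemma~\ref{lem:weights} and Theorem~\ref{thm:count} with $X\asymp P^2$,
\[
\beta\ll P^n+P\sum_{\rho=2}^nT^{-\rho}P^{n+\rho+2\varepsilon}\ll P^{n+2\varepsilon}\Big(1+\frac{P^3}{T^2}\Big).
\]
By \eqref{eq:degrees} and Lemma~\ref{lem:good} we have $\alpha\gg P^{n-d}/\log P$. Proposition~\ref{prop:amp} now yields
\[
T^\delta\gg P^{(n-2d)/2-2\varepsilon}\Big(1+\frac{P^3}{T^2}\Big)^{-1/2}.
\]
We let $T\to\infty$ and then $\varepsilon\to0$. The choice $P=T^{2/3}$ gives $\delta\geq(n-2d)/3$, and the choice $P=cT$ gives $\delta\geq(n-2d-1)/2$. \qed

\medskip
Corollary~\ref{cor:main} follows, since every arithmetic manifold of dimension $n\geq4$, $n\neq7$, has type I or II, and type II then forces $n\geq5$.

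\begin{remark}\label{rem:loss}
The factor $P$ in the bound for $\beta$ comes only from the terms $T_\p^2$ of $A^2$. If it could be removed, the argument would give $e(M)\geq(n-2d)/2$. For $d=1$ this is the exponent of \cite{BM23}, which is the largest allowed by Sarnak's purity conjecture \cite{Sa}. We have not been able to remove it.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:triality}}
By \eqref{eq:degrees} and Lemma~\ref{lem:good},
\[
\alpha\gg\frac{P^7}{\log P},\qquad w(1)\ll P^{11},\qquad
\sum_{\gamma\in\Lambda\backslash G^+}w(\gamma)=\Big(\sum_\p\deg_\G\p\Big)^2\ll P^{22}.
\]
Since $\Lambda$ is discrete, each coset $\Lambda\gamma$ contains $O(1)$ elements with $\nu\neq0$.

Let $\gamma\neq1$ contribute to $\beta$, say $\gamma\in C_\p C_\q$. It lies in the torsion-free factor of $K$, so it is not central and $\Ad\gamma\neq1$. The weights of $\mu$ on the Lie algebra of $\G$ lie between $-2$ and $2$. Hence, in a fixed $k$-basis, the entries of $\Ad\gamma-1$ lie in $\mathfrak a(\p\q)^{-2}$ for a fixed fractional ideal $\mathfrak a$. They are bounded at the real places other than $v_0$, where $\G$ is compact. By the product formula, some entry has absolute value $\gg P^{-4}$ at $v_0$.

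As $\gamma$ lies in a fixed compact set, it follows that $\|\bar\gamma-1\|\gg P^{-4}$. Lemma~\ref{lem:volume} with $j=1$ gives $\nu(\gamma)\ll P^4/T$. Therefore
\[
\beta\ll P^{11}+P^{26}/T .
\]
Take $P=T^{1/15}$. Proposition~\ref{prop:amp} gives $T^\delta\gg P^{3/2}/\log P$, and so $\delta\geq1/10$. \qed

\section{Examples}\label{sec:examples}

\subsection{Manifolds of type II}
Let $D$ be the quaternion algebra over $\Q$ with generators $\mathbf i,\mathbf j$, where $\mathbf i^2=-1$ and $\mathbf j^2=3$. It is a division algebra that splits over $\R$. The diagonal skew-Hermitian form $\langle\mathbf j,\mathbf i,\dots,\mathbf i\rangle$ on $D^m$ has signature $(2m-1,1)$ up to sign. For $m\geq3$, Theorem~\ref{thm:main} gives power growth on every manifold in the resulting commensurability class. The group $\bH$ is the isometry group of the last $m-1$ coordinates. It fixes pointwise the geodesic determined by the first coordinate.

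\subsection{Trialitarian manifolds}
Let $\mathbb O$ be an octonion algebra over $k$ that is definite at every real place. Triality gives an action of the symmetric group $\mathfrak S_3$ on the spin group of the norm form of $\mathbb O$, with fixed subgroup $\mathbf{Aut}(\mathbb O)$ of type $G_2$ \cite[\S35]{KMRT}.

Let $k'/k$ be a cubic extension with exactly one complex place, lying over $v_0$. Twist the spin group by the corresponding $\mathfrak S_3$-torsor. The resulting group $\G$ has type ${}^6D_4$, contains $\mathbf{Aut}(\mathbb O)$, and is compact at the real places other than $v_0$. At $v_0$ it is the twist of $\mathrm{Spin}(8)$ by an involution with fixed group $\mathrm{Spin}(7)$, that is, $\mathrm{Spin}(7,1)$. Varying $k'$ gives infinitely many commensurability classes to which Theorem~\ref{thm:triality} applies.

\subsection{Absence of rational Cartan involutions}\label{sec:noCartan}
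Finally, we check that the groups of type II and the trialitarian groups do not satisfy the hypothesis of \cite{BM20}. Suppose that a $k$-automorphism $\sigma$ of $\G$ is a Cartan involution at $v_0$. Then it is induced by the reflection of $\HH^n$ in a point.

In type II, $\sigma$ is conjugation by an orthogonal transformation of $W$ whose eigenspaces have dimensions $1$ and $n$. The eigenline is determined by $\sigma$, so it descends to a subspace of $V$ of rank $1$. This is impossible, as $D$ is a quaternion division algebra.

In the trialitarian case, the reflection in a point reverses the orientation of $\HH^7$. So $\sigma$ acts non-trivially on the Dynkin diagram. This action must commute with the Galois action, whose image is $\mathfrak S_3$. That is impossible, as $\mathfrak S_3$ has trivial centre.

Thus a rational Cartan involution is not a necessary condition for power growth.

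\end{document}
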